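\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\define}[1]{\textit{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
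\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}

\title{Shift operators and the monodromy of symplectic fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rational cohomology of a symplectic fibration is determined by its monodromy.
That is, if the fibre is closed and nonnegatively monotone and its symplectic form has a closed extension, then the complex $Rp_*\Q$ depends only on the homomorphism from the fundamental group of the base to $\Symp/\Ham$.
For an arbitrary closed fibre, we prove that it depends only on the fibration over the 2-skeleton.
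The method is to assemble shift operators into a local system on the free loop space of the base, and to apply Goodwillie's theorem to it.
We also show that every bounded complex of integral representations of the fundamental group occurs as a summand.
As an application, the symplectic analogue of Deligne's degeneration theorem holds for virtually free monodromy, and can fail on any page for free abelian monodromy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Leray spectral sequence of a symplectic fibration}

For a smooth projective morphism $p:P\to B$, the Leray spectral sequence with rational coefficients degenerates at $E_2$.
This is the theorem of Blanchard \cite{Bla56} and Deligne \cite{Del68}.
It says that $H^*(P;\Q)$ can be computed from the action of $\pi_1(B)$ on the cohomology of the fibre.
The proof uses the hard Lefschetz theorem, which is false for symplectic manifolds.
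In this paper we ask what is left of the conclusion.

The symplectic counterpart of a smooth projective morphism is a \define{locally Hamiltonian fibration}.
This is a smooth fibre bundle $p:P\to B$ with a closed 2-form $\Omega$ on $P$ which makes each fibre symplectomorphic to a given closed symplectic manifold $(M,\omega)$.
The $\Omega$-orthogonal complements of the fibres define a connection.
Its holonomy is symplectic, and is Hamiltonian around contractible loops \cite[Chapter~6]{MS17}.
We obtain a homomorphism
\begin{equation}\label{eq:monodromy}
\mu:\pi_1(B)\to\Symp(M)/\Ham(M),
\end{equation}
well defined up to conjugacy, which we call the \define{monodromy}.
When $H^1(M;\R)=0$, every bundle with structure group $\Symp(M)$ carries such a form, and the target of $\mu$ is the symplectic mapping class group.

The splitting theorems of symplectic topology concern Hamiltonian fibrations, for which $\mu$ is trivial.
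Lalonde, McDuff and Polterovich \cite{LMP99} and McDuff \cite{McD00} used the Seidel map \cite{Sei97} to show that $H^*(P;\Q)\cong H^*(B;\Q)\otimes H^*(M;\Q)$ when $B=S^2$.
Lalonde and McDuff extended this to further bases and conjectured it for all bases \cite{LM03}; see also \cite{Hal03,Ked04}.
Abouzaid, McLean and Smith proved an integral version over $S^2$ \cite{AMS21}.
Bai, Pomerleano and Xu obtained splitting over any field for stably rational bases \cite{BPX24}.

Our main theorem allows any monodromy and any base.
Following \cite{LJ21}, we call $M$ \define{nonnegatively monotone} if every $A\in\pi_2(M)$ with $\omega(A)>0$ has $c_1(A)\ge0$.
Monotone, Calabi--Yau and symplectically aspherical manifolds have this property.

\begin{theorem}[Monodromy invariance]\label{thm:main}
Let $M$ be closed and nonnegatively monotone.
If two locally Hamiltonian fibrations $p_0:P_0\to B$ and $p_1:P_1\to B$ with fibre $M$ have conjugate monodromy, then
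\begin{equation}\label{eq:main}
Rp_{0*}\Q\cong Rp_{1*}\Q
\end{equation}
in the derived category of sheaves on $B$.
In particular, their Leray spectral sequences are isomorphic from the $E_2$-page onwards, and $H^*(P_0;\Q)\cong H^*(P_1;\Q)$ as $H^*(B;\Q)$-modules.
\end{theorem}

The monodromy only describes the fibration over the 1-skeleton of $B$.
The fibration can be changed over each higher cell by an element of a homotopy group of $\Ham(M)$, and the theorem says that no combination of such changes is visible in $Rp_*\Q$.
For example, if $\mu$ lifts to a homomorphism to $\Symp(M)$, then $P$ has the Betti numbers of the associated flat bundle.
For trivial $\mu$, the theorem reduces to the splitting conjectured by Lalonde and McDuff for these fibres.
The closed form is needed, as the torus bundle $S^3\times S^1\to S^2$ shows.

\begin{corollary}[Degeneration]\label{cor:degeneration}
Let $M$ be closed and nonnegatively monotone.
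If the image of $\mu$ is virtually free, then $Rp_*\Q\cong\bigoplus_qR^qp_*\Q[-q]$, so the Leray spectral sequence degenerates at $E_2$.
\end{corollary}

Some hypothesis on the monodromy group is necessary here.
The next theorem shows that the fundamental group can contribute any complex of integral representations.

\begin{theorem}[Realisation]\label{thm:realisation}
Let $\cE=(E^0\to\dots\to E^l)$ be a complex of $\pi_1(B)$-modules which are free of finite rank over $\Z$.
There is a locally Hamiltonian fibration $p:P\to B$ with closed aspherical fibre such that $\cE\otimes\Q[-1]$ is a direct summand of $Rp_*\Q$.
For every $k\ge2$, there is such a fibration over the torus $T^k$ whose Leray differential $d_k$ is nonzero.
\end{theorem}

Thus Deligne's theorem is false for symplectic fibrations, and for nonnegatively monotone fibres its failure is determined by \eqref{eq:monodromy}.

\subsection{Arbitrary closed fibres}

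Without an assumption on $M$, we prove a statement which is weaker by one dimension.

\begin{theorem}[Invariance from the 2-skeleton]\label{thm:two}
Let $M$ be any closed symplectic manifold.
Suppose that two locally Hamiltonian fibrations with fibre $M$ are isomorphic over a neighbourhood of the 2-skeleton of a triangulation of $B$.
Suppose the isomorphism is symplectic on the fibres and identifies the cohomology classes of the two closed forms.
Then \eqref{eq:main} holds.
\end{theorem}

We expect Theorem~\ref{thm:main} to hold for all closed $M$, but we do not prove this.
Its hypothesis on $M$ is used only to exclude sphere bubbles in Section~\ref{sec:floer}.
Removing it by our method would require a coherent system of virtual chains, whereas Theorem~\ref{thm:two} needs only the virtual fundamental class.

\subsection{Shift operators and descent}

Theorems~\ref{thm:main} and \ref{thm:two} follow from a statement about a single fibration.
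Write $\cA(P)$ for the local system of complexes whose stalks are the rational chains on the fibres of $P$.
It is dual to $Rp_*\Q$.

\begin{theorem}[Descent]\label{thm:descent}
Let $P\to X$ be a locally Hamiltonian fibration with closed fibre $M$.
Set $k=1$ if $M$ is nonnegatively monotone and $k=2$ otherwise, and let $c:X\to X_{\le k}$ be the $k$-th Postnikov stage.
Then $\cA(P)$ is a direct summand of a local system pulled back along $c$.
\end{theorem}

For a Hamiltonian action of a torus $T$, Liebenschutz-Jones constructed a shift operator on $(S^1\times T)$-equivariant Floer cohomology for each cocharacter of $T$ \cite{LJ21}.
These are Floer-theoretic versions of the operators of Maulik and Okounkov \cite{MO19}, and they were extended to compact groups in \cite{GMP23}.
The cocharacters form the fundamental group of the free loop space $\cL BT$.
One may therefore think of the Floer complex as an $S^1$-equivariant local system on $\cL BT$, with the shift operators as its monodromy.

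We construct such a local system $\cF$ on $\cL X$ for an arbitrary base $X$.
Over the constant loops it is a periodic version of $\cA(P)$, with the trivial circle action.
By Goodwillie's theorem \cite{Goo85}, the equivariant cohomology of the loop space of a simply connected space becomes that of a point when the equivariant parameter $\uu$ is inverted.
The same is true with coefficients in a unipotent local system.
Now $\cF$ has finite rank, so it can be made unipotent along the loops in the universal cover, by dividing the shift operators by their eigenvalues.
Inverting $\uu$ then leaves only the fundamental group.

Floer theory in families goes back to Seidel \cite{Sei97}, Hutchings \cite{Hut08} and Savelyev \cite{Sav08}.
The simplicial form we use follows Pardon \cite[Section~10]{Par16}; compare \cite{OT19}.
Inverting $\uu$ in Floer theory was studied by Zhao \cite{Zha19}, for loops in the symplectic manifold.
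Here it is applied to loops in the base.

\subsection{Notation}

The manifold $M$ is connected and has dimension $2n$.
The bases $B$ and $X$ are connected smooth manifolds, not necessarily compact.
We write $Y_{hS^1}$ for the Borel construction of an $S^1$-space $Y$, and $\uu$ for the generator of $H^2(BS^1;\Z)$.

\subsection{Outline}

\begin{description}
\item[Section~\ref{sec:algebra}] We prove a descent criterion for local systems which extend to a free loop space.
\item[Section~\ref{sec:floer}] We construct the Floer local system and prove Theorem~\ref{thm:descent} for $k=1$.
\item[Section~\ref{sec:general}] We prove Theorem~\ref{thm:descent} for $k=2$.
\item[Section~\ref{sec:monodromy}] We deduce Theorems~\ref{thm:main} and \ref{thm:two} and Corollary~\ref{cor:degeneration}.
\item[Section~\ref{sec:examples}] We prove Theorem~\ref{thm:realisation} using torus bundles.
\item[Appendix~\ref{app}] We prove two topological lemmas.
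\end{description}

\section{Local systems on free loop spaces}\label{sec:algebra}

\subsection{Local systems}

Let $\K$ be a field of characteristic zero.
A \define{local system} on a space $X$ is a functor from the $\infty$-groupoid of $X$ to the derived $\infty$-category of $\K$.
On a manifold, this is the same as a complex of sheaves with locally constant cohomology.
We grade homologically, so that $[1]$ raises degrees and
\[
\Ext^m(\cA,\cB)=\Hom(\cA,\cB[m])=H^m(X;\sHom(\cA,\cB)).
\]
Truncations are formed stalkwise, and the \define{homology sheaves} of a local system are representations of $\pi_1(X)$.
On a connected space, a morphism is an equivalence if it is one at a single point.

For a map $f$, the pullback $f^*$ has a left adjoint $f_!$, given by taking chains on the homotopy fibres.
It commutes with base change in homotopy pullback squares.
In this notation $\cA(P)=p_!\Q$.

\begin{definition}
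A local system $\cA$ on $X$ \define{descends along} $c:X\to Z$ if it is a direct summand of $c^*\cG$ for some local system $\cG$ on $Z$.
\end{definition}

Every morphism $\cA\to c^*\cG$ factors through the unit $\epsilon:\cA\to c^*c_!\cA$.
Hence $\cA$ descends if and only if $\epsilon$ has a left inverse.

\begin{lemma}\label{lem:reduction}
Let $\cA$ be defined over $\Q$.
Let $e:Z'\to Z$ be a finite covering, with pullbacks $e:X'\to X$ and $c':X'\to Z'$.
If $e^*\cA\otimes\K$ descends along $c'$, then $\cA$ descends along $c$.
\end{lemma}

\begin{proof}
Regard all local systems as defined over $\Q$.
By transfer, $\cA$ is a summand of $e_!(e^*\cA\otimes\K)$.
By base change, $e_!c'^*\cG\simeq c^*e_!\cG$.
\end{proof}

\subsection{Goodwillie's theorem}

Let $Y$ be a simply connected space, and let $y\in\cL Y$ be a constant loop.
We need Goodwillie's theorem \cite{Goo85} with a bound which is independent of $Y$.
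A proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:goodwillie}
For every $\Q$-vector space $W$ and every $b\ge0$, the class $\uu^b$ annihilates $H^b_{S^1}(\cL Y,y;W)$.
\end{lemma}

We have $\pi_1((\cL Y)_{hS^1})=\pi_1(\cL Y)=\pi_1(\Omega Y)=\pi_2(Y)$.
Write $\K_\chi$ for the rank-one local system of a character $\chi$.

\begin{lemma}\label{lem:character}
If $\chi:\pi_1(\cL Y)\to\K^\times$ is nontrivial, then $H_*(\cL Y;\K_\chi)=0$.
\end{lemma}

\begin{proof}
By the Serre spectral sequence of $\cL Y\to Y$, it suffices to treat $\Omega Y$.
This is a connected H-space.
Translation by a loop $\gamma$ in $\Omega Y$ is a homotopy from the identity to itself, so $\chi(\gamma)$ acts as the identity on $H_*(\Omega Y;\K_\chi)$.
Choose $\gamma$ with $\chi(\gamma)\ne1$.
\end{proof}

\subsection{The descent criterion}

Let $X$ have the homotopy type of a connected finite-dimensional CW complex.
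Let $c:X\to Z$ be a fibration with simply connected fibre $Y$.
Denote by $E$ the Borel construction of the space of free loops in $X$ which lie in a fibre of $c$.
We have maps
\[
X\times BS^1\xrightarrow{\ i\ }E\xrightarrow{\ r\ }Z\times BS^1,
\]
where $i$ includes the constant loops and $r$ has fibre $\cL Y$.
Set $q=r\circ i=c\times\mathrm{id}$, and let $\pr:X\times BS^1\to X$ be the projection.

\begin{definition}
A local system $\cF$ on $E$ is \define{triangular} if it has finitely many nonzero homology sheaves, and there is a finite set $\Xi$ of characters of $\pi_1(E)$ with the following properties.
The characters are trivial on $\pi_1(X)$ and have distinct restrictions to $\pi_1(\cL Y)$.
Each homology sheaf of $\cF$, restricted to $\cL Y$, has a finite filtration with quotients $\K_\chi\otimes W$, where $\chi\in\Xi$ and $W$ is a vector space.
\end{definition}

\begin{proposition}[Descent criterion]\label{prop:criterion}
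Let $\cA$ be a local system on $X$.
If $\pr^*\cA$ is a direct summand of $i^*\cF$ for a triangular local system $\cF$, then $\cA$ descends along $c$.
\end{proposition}

\begin{proof}
Choose trivialisations of the local systems $i^*\K_\chi$.
The units of the adjunction $(r_!,r^*)$ then give a morphism
\[
\eta:i^*\cF\to q^*\cG,\qquad\cG=\bigoplus_{\chi\in\Xi}r_!(\cF\otimes\K_{\chi^{-1}}).
\]
Let $\cC$ be its cone and $\delta\in\Ext^1(\cC,i^*\cF)$ the connecting morphism.

\emph{Step 1: a single point of $X$.}
Fix $x\in X$, and let $Y$ be the fibre through $x$.
Write $\cC_x$ and $\cF_x$ for the restrictions to $\{x\}\times BS^1$.
We claim that each group $\Ext^b(\cC_x,\cF_x)$, computed over $BS^1$, is annihilated by a power of $\uu$.

By base change, $\cC_x$ is the value of an exact functor on the restriction of $\cF$ to $(\cL Y)_{hS^1}$.
That restriction is a finite iterated extension of shifts of local systems $\K_\chi\otimes W$.
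On $\K_\chi\otimes W$, the summands of $\cG$ indexed by the other characters vanish by Lemma~\ref{lem:character}, so the functor takes the value $C_*(\cL Y,x)\otimes W$.
Likewise, $\cF_x$ is a finite iterated extension of shifts of constant local systems $W'$.
We have
\[
\Ext^b\big(C_*(\cL Y,x)\otimes W,\,W'\big)=H^b_{S^1}\big(\cL Y,x;\Hom(W,W')\big),
\]
which is annihilated by a power of $\uu$ by Lemma~\ref{lem:goodwillie}.
The property that every degree is annihilated by some power of $\uu$ passes to extensions in either variable, by the long exact sequences.
This proves the claim.

\emph{Step 2: all of $X$.}
The skeleta of $X$ give a finite filtration of $\Ext^*(\cC,i^*\cF)$.
Its quotients are subquotients of the groups $H^a(X;\Ext^b(\cC_x,\cF_x))$, on which $\uu$ acts through the coefficients.
By Step~1, any class moves one step down the filtration after multiplication by a power of $\uu$.
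Hence $\uu^N\delta=0$ for some $N$.
Consequently there is a morphism
\[
\rho:q^*\cG\to i^*\cF[2N]\qquad\text{with}\qquad\rho\circ\eta=\uu^N.
\]

\emph{Step 3: removing $\uu$.}
Let $\alpha:\pr^*\cA\to i^*\cF$ and $\beta:i^*\cF\to\pr^*\cA$ satisfy $\beta\alpha=\mathrm{id}$.
The morphism $\eta\alpha$ factors through the unit of $(q_!,q^*)$.
By base change, this unit is $\pr^*\epsilon:\pr^*\cA\to\pr^*c^*c_!\cA$.
Write $\eta\alpha=\theta\circ\pr^*\epsilon$ and set $\phi=\beta\rho\theta$.
Then
\begin{equation}\label{eq:phi}
\phi\circ\pr^*\epsilon=\uu^N\cdot\mathrm{id}.
\end{equation}
Both the source and the target of $\phi$ are pulled back from $X$.
By the K\"unneth formula, $\phi=\sum_j\phi_j\uu^j$ with $\phi_j:c^*c_!\cA\to\cA[2N-2j]$.
The coefficient of $\uu^N$ in \eqref{eq:phi} is $\phi_N\circ\epsilon=\mathrm{id}$.
\end{proof}

\begin{corollary}[Finite rank]\label{cor:finite}
Let $\cA$ be a local system on $X$ over $\Q$, and let $\K$ be algebraically closed.
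Let $\cF$ be a local system on $(\cL X)_{hS^1}$ whose stalks have finite-dimensional total homology over $\K$.
If $\pr^*\cA\otimes\K$ is a direct summand of the restriction of $\cF$ to the constant loops, then $\cA$ descends along $X\to B\pi_1(X)$.
\end{corollary}

\begin{proof}
Take $Z=B\pi_1(X)$ and pull $\cF$ back to $E$.
The constant loops give a splitting $\pi_1(E)=\pi_2(X)\rtimes\pi_1(X)$.
The abelian group $\pi_2(X)$ acts on the finite-dimensional homology of a stalk, so it acts by triangular matrices in a suitable basis.
The finitely many characters on the diagonal are permuted by $\pi_1(X)$.
By Lemma~\ref{lem:reduction}, we may pass to a finite cover and assume that each of them is fixed.
Each then extends to a character of $\pi_1(E)$ which is trivial on $\pi_1(X)$.
Thus $\cF$ is triangular, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\section{Equivariant Floer theory in families}\label{sec:floer}

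\subsection{Assumptions and statement}

In this section, $M$ is nonnegatively monotone and $p:P\to X$ is a locally Hamiltonian fibration with fibre $M$.
Set $\cA=\cA(P)$.
The \define{Novikov field} $\Lambda$ consists of the series $\sum_ja_jT^{\lambda_j}$ with $a_j\in\C$ and real exponents $\lambda_j\to\infty$.
It is algebraically closed.

\begin{theorem}[Floer local system]\label{thm:floer}
There is a local system $\cF$ over $\Lambda$ on $(\cL X)_{hS^1}$, with finite-dimensional homology in each degree, whose restriction to $X\times BS^1$ is equivalent to $\bigoplus_{j\in\Z}\pr^*\cA[2j]\otimes\Lambda$.
\end{theorem}

We use the standard analysis of pseudoholomorphic sections in finite-dimensional families: transversality for sections and for simple spheres, Gromov--Floer compactness, gluing and coherent orientations.
See \cite{FH93,HS95,MS12,Sei97} and \cite[Section~9]{Sei08}.
We also use two standard consequences for nonnegatively monotone $M$.
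Continuation maps are quasi-isomorphisms.
The PSS map from $H_*(M;\Lambda)$ to the $\Z/2$-graded Floer homology of a Hamiltonian is an isomorphism \cite{PSS96}, \cite[Section~12.1]{MS12}.

\subsection{Simplices and paths}

We model $(\cL X)_{hS^1}$ by its smooth singular simplices, ignoring degeneracies.
An $m$-simplex $\sigma$ consists of a smooth map $\Delta^m\to\C\PP^\infty$ and a smooth map $\ell_\sigma:S_\sigma\to X$.
Here $S_\sigma\to\Delta^m$ is the pullback of the Hopf bundle, with its connection.

We describe a local system using the dg nerve \cite[Section~1.3.1]{Lur17}.
We must give a complex $C_v$ for each vertex $v$, and a map $F_\sigma:C_{\sigma(0)}\to C_{\sigma(m)}$ of degree $m-1$ for each $m$-simplex with $m\ge1$.
The maps attached to edges must be quasi-isomorphisms, and we require
\begin{equation}\label{eq:nerve}
[d,F_\sigma]=\sum_{0<j<m}\pm\big(F_{\partial_j\sigma}-F_{\sigma[j,m]}\circ F_{\sigma[0,j]}\big).
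\end{equation}
The signs are those of the boundary of the cube $[0,1]^{m-1}$.

Fix Adams's families of paths \cite{Ada56}.
For each $m\ge1$, this is a family of paths $\R\to\Delta^m$ from vertex $0$ to vertex $m$, stationary at both ends and parametrised by $(t_1,\dots,t_{m-1})\in[0,1]^{m-1}$.
On the face $t_j=0$ it is the family for $\partial_j\Delta^m$.
As $t_j\to1$, the paths stop at vertex $j$ for a time tending to infinity, and break into paths from the families for $[0,j]$ and $[j,m]$.
These families exist by induction, because $\Delta^m$ is convex.

\subsection{The Floer complex of a loop}

A vertex $v$ is a circle $S_v$ with a map $\ell_v:S_v\to X$.
The circle has an angular form $dt$, but no base point.
Choose a function $H$ on $\ell_v^*P$ such that the horizontal sections for $\Omega+d(H\,dt)$ are nondegenerate.
Choose also a generic fibrewise compatible almost complex structure.

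Let $C_v$ be the resulting Floer complex over $\Lambda$.
It is generated by the orientation lines of the finitely many horizontal sections, in all homotopy classes.
Here and below, a pseudoholomorphic section $w$ is counted with the weight $T^{\int w^*\Omega}$.
This weight is invariant under homotopies of $w$ relative to its ends, since $\Omega$ is closed on $P$, and it is multiplicative under breaking.
The complex is $\Z/2$-graded, and we regard it as a 2-periodic $\Z$-graded complex.
None of these definitions uses a base point on $S_v$.

\subsection{Continuation cylinders}

Let $\sigma$ be an $m$-simplex.
Pull $S_\sigma$ back along a path in Adams's family.
The connection identifies the result with $\R\times S^1$ up to rotation, so it is a Riemann surface.
It maps to $X$ by $\ell_\sigma$, and its ends are cylinders over $S_{\sigma(0)}$ and $S_{\sigma(m)}$.
Pulling back $P$, we obtain a family of locally Hamiltonian fibrations over cylinders, parametrised by the cube.

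A \define{Floer datum} for $\sigma$ assigns to each member a fibrewise compatible almost complex structure $J$ and a 1-form $K$ on the total space which vanishes on vertical vectors.
We use the connection of $\Omega+dK$.
On the ends and on the long necks, $(K,J)$ must agree with the data of the vertices.
On the boundary of the cube, it must agree with the data of the faces of $\sigma$, compatibly with gluing.
The spaces of choices are contractible, so Floer data can be chosen by induction on $m$.

\begin{lemma}\label{lem:bubbles}
The Floer data can be chosen so that the parametrised moduli spaces of sections of virtual dimension at most one are regular, and no sequence in them with bounded energy develops a sphere bubble.
\end{lemma}

\begin{proof}
For vertices, this is \cite{HS95}.
For $m\ge1$, suppose the data of the faces have been chosen, and perturb relative to the boundary of the cube.
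Varying $K$ on an open subset of the cylinder makes the sections regular, and makes their evaluation maps transverse to any given countable family of smooth maps.
It does not affect the spheres in the fibres.
Varying $J$ makes the simple spheres regular in the family indexed by the cube and the cylinder.

Suppose a limit has bubbles.
Each nonconstant bubble has positive area, and so has $c_1\ge0$.
If the total Chern number of the bubbles is positive, then the remaining broken section has virtual dimension at most $-1$, which is impossible.
Otherwise, a section from a moduli space of dimension at most one meets a simple sphere with $c_1=0$.
The total space of the family of fibrations has dimension $(m-1)+2+2n$.
The simple spheres with $c_1=0$ and one marked point form a space of dimension $(m-1)+2+2n-4$, so they sweep out a subset of codimension four.
The sections sweep out a subset of dimension at most three.
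Generically these subsets are disjoint, whatever the value of $m$.
A bubble attached to a Floer trajectory at a vertex is excluded by the choice of data at that vertex.
\end{proof}

Let $F_\sigma$ count the isolated sections in the family.
The energy of a section differs from $\int w^*\Omega$ by a curvature integral and by terms depending only on its limits.
These are bounded uniformly over the cube, so the count converges in $\Lambda$.

By Lemma~\ref{lem:bubbles}, the ends of a one-dimensional moduli space are of three kinds.
A Floer trajectory can break off at an end of the cylinder, the parameter can reach $t_j=0$, or it can reach $t_j=1$.
These give the three kinds of term in \eqref{eq:nerve}.
For an edge, trivialise the fibration by parallel transport in the $\R$-direction.
This identifies $F_\sigma$ with a continuation map, up to rescaling the generators by powers of $T$.
Hence it is a quasi-isomorphism, and we have constructed $\cF$.

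\subsection{Constant loops}

Let $\cF'$ be the pullback of $\cF$ along
\[
P\times BS^1\to X\times BS^1\to(\cL X)_{hS^1}.
\]
By adjunction, a morphism from $\pr^*\cA\otimes\Lambda$ to the restriction of $\cF$ is the same as a morphism $\Lambda\to\cF'$.
To give one, we assign to each $m$-simplex $\sigma$ of $P\times BS^1$ an element $\psi_\sigma\in C_{\sigma(m)}$ of degree $m$, such that
\begin{equation}\label{eq:pss}
d\psi_\sigma=\sum_{0\le j<m}\pm\big(\psi_{\partial_j\sigma}-F_{\sigma[j,m]}\psi_{\sigma[0,j]}\big).
\end{equation}
This is \eqref{eq:nerve} for the cone on $\sigma$, with the complex $\Lambda$ at the cone point.

Choose families of paths in $\Delta^m$, parametrised by $(t_0,\dots,t_{m-1})\in[0,1]^m$, which run from a variable starting point to vertex $m$.
On $t_j=0$ we use the family for $\partial_j\Delta^m$.
On $t_j=1$ we use the family for $[0,j]$, followed by Adams's family for $[j,m]$.

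Each path gives a cylinder mapping to $X$, as before.
The loops are now constant, so the incoming end is mapped to $p(y)$, where $y\in P$ is the image of the starting point.
We close this end by adding a point, which needs no choice of angle.
Let $\psi_\sigma$ count the isolated sections over the resulting planes which take the value $y$ at the added point.

Floer data are chosen as in Lemma~\ref{lem:bubbles}.
There is one further degeneration, in which a tree of spheres joins the section to $y$.
All the spheres have $c_1\ge0$, so replacing them by simple spheres does not increase the virtual dimension, and these configurations have codimension at least two.
The ends of the one-dimensional moduli spaces therefore give \eqref{eq:pss}.

\begin{proof}[Proof of Theorem~\ref{thm:floer}]
Since $\cF$ is 2-periodic, $\psi$ extends to a morphism from $\bigoplus_j\pr^*\cA[2j]\otimes\Lambda$.
It suffices to check that this is an equivalence at one point $v$ of $X\times BS^1$.
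We may begin the inductive choice of data over that point.
On the constant simplices at $v$, take translation-invariant data.
Then $F_\sigma$ is the identity for the constant edge, and is zero for the higher constant simplices.

Fix regular PSS data on the plane.
Use them, independently of the cube parameter, for those simplices of the fibre $M$ which are transverse to the PSS evaluation maps.
These simplices compute $H_*(M)$, and on them $\psi$ is the PSS map.
It is an isomorphism onto the Floer homology of the contractible orbits.
The noncontractible orbits form an acyclic summand, by continuation to a small Hamiltonian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent} for $k=1$]
Truncate $\cF$ to the degrees $0,\dots,2n$.
The stalks of the truncation have finite-dimensional total homology.
Truncation commutes with pullback and with direct sums, and the homology of $\cA$ lies in these degrees.
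By Theorem~\ref{thm:floer}, the restriction of the truncation to the constant loops has $\pr^*\cA\otimes\Lambda$ as a summand.
Apply Corollary~\ref{cor:finite}.
\end{proof}

\section{Arbitrary closed fibres}\label{sec:general}

In this section, $M$ is any closed symplectic manifold.
We replace the Floer local system by one of infinite rank, which is defined topologically.
Holomorphic curves are needed only to split $\cA=\cA(P)$ off from it.

\subsection{The virtual fundamental class}

We use the following result \cite{Par16,AMS21,HS24}.
Let $\widehat W$ be a closed symplectic manifold with a tame almost complex structure, and let $A\in H_2(\widehat W;\Z)$.
The compact space $\overline{\cM}_{0,2}(\widehat W,A)$ of stable maps carries a linear functional on its rational \v{C}ech cohomology of degree $\dim\widehat W+2c_1(A)-2$.
Consider the open subset of regular maps with smooth domain and no automorphisms.
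On compactly supported classes from this subset, the functional is integration.

Our targets will be open manifolds.
The next lemma, proved in Appendix~\ref{app}, places them inside closed ones.

\begin{lemma}\label{lem:closing}
Let $W$ be a symplectic manifold with a tame almost complex structure, and let $W'\subset W$ be open and relatively compact.
For some ball $D\subset\C^l$, the almost complex manifold $W'\times D$ is isomorphic to an open subset of a closed symplectic manifold with a tame almost complex structure.
\end{lemma}

\subsection{Transport along spheres}

The following is a parametrised Seidel map for a single section class; compare \cite{LM03,LO08,BPX24}.

\begin{proposition}\label{prop:transport}
Let $L$ be a complex line bundle over a finite connected polyhedron $R$.
Let $f:\PP(L\oplus\C)\to X$ be constant on the sphere over a point $r_0\in R$.
Let $f_0,f_\infty:R\to X$ be its restrictions to the two standard sections.
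Then there is a morphism $f_0^*\cA\to f_\infty^*\cA$ which induces the identity of $H_*(M;\Q)$ at $r_0$.
\end{proposition}

\begin{proof}
Embed $R$ in $\C^a\times\C\PP^b$ so that $L$ is the restriction of the tautological bundle.
The sphere bundle extends to a holomorphic bundle $C$ with K\"ahler total space.
The map $f$ extends to $C|_U$ for a connected open neighbourhood $U$ of $R$.
After a homotopy fixing the sphere over $r_0$, we may assume that $f$ is smooth, and is constant over a small ball $U_0\ni r_0$.

Set $W=f^*P$.
Pull back a fibrewise compatible almost complex structure from $P$.
Extend it to $W$ using the connection and the complex structure of $C$, so that $W\to C$ is holomorphic.
After shrinking $U$, it is tamed by $f^*\Omega+\kappa\,\omega_C$ for large $\kappa$.
Over $U_0$, the almost complex manifold $W$ is the product $U_0\times M\times\PP^1$.
By Lemma~\ref{lem:closing}, after shrinking $U$ again and multiplying it by a ball, we may assume that $W$ is open in a closed manifold $\widehat W$.

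Let $A\in H_2(W;\Z)$ be the class of a factor $\PP^1$ over $U_0$, so that $c_1(A)=2$.
Let $\cM\subset\overline{\cM}_{0,2}(\widehat W,A)$ be the open set of maps which lie in $W$ and represent $A$ there.
The projection of such a map to $U$ has zero area, so it is constant.
We obtain an evaluation map
\[
\ev:\cM\to W\times_UW.
\]
It is proper by Gromov compactness, because $W\to U$ is proper.
Pulling back by $\ev$ and applying the virtual class defines a functional on $H_c^{\dim W+2}(W\times_UW)$.
The manifold $W\times_UW$ has dimension $\dim W+2n+2$, so this functional is Poincar\'e dual to a class
\[
\Theta\in H^{2n}(W\times_UW;\Q).
\]

Over $U_0$, a curve in class $A$ has zero area in $M$ and degree one on $\PP^1$.
Hence it is constant in $M$.
Consider the open set where the two marked points have distinct images $z_1\ne z_2$ in $\PP^1$.
There the curves are embedded and regular, and $\ev$ identifies $\cM$ with $U_0\times\Delta_M\times\{z_1\ne z_2\}$.
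On this set, $\Theta$ is therefore the class of the diagonal $\Delta_M$.

Restrict $\Theta$ to $f_0^*P\times_Rf_\infty^*P$.
The result is a morphism $f_0^*\cA\otimes f_\infty^*\cA\to\Q[2n]$.
By fibrewise Poincar\'e duality, it is a morphism $f_0^*\cA\to f_\infty^*\cA$.
At $r_0$ it is induced by the diagonal, so it is the identity.
\end{proof}

\subsection{Proof of descent}

\begin{proof}[Proof of Theorem~\ref{thm:descent} for $k=2$]
Take $Z=X_{\le2}$ in Section~\ref{sec:algebra}.
The fibre $Y$ is 2-connected, so $\cL Y$ is simply connected.
Every local system on $E$ with finitely many nonzero homology sheaves is therefore triangular, with $\Xi=\{1\}$.

Let $\cS$ be the homotopy fibre product of $i:X\times BS^1\to E$ with itself.
A path between two constant loops is a map from a sphere.
Thus $\cS$ is the Borel construction of the space of maps from $S^2$ to the fibres of $c$, where $S^1$ acts by rotation.
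It is connected, because $Y$ is 2-connected.
Its two projections $a_0,a_\infty:\cS\to X\times BS^1$ evaluate at the poles.
Choose a constant sphere $s\in\cS$, and set
\[
\cH=\sHom(a_0^*\pr^*\cA,\ a_\infty^*\pr^*\cA).
\]

Model $\cS$ by a simplicial complex.
By Proposition~\ref{prop:transport}, the identity in $H^0(s;\cH)$ extends to every finite connected subcomplex containing $s$.
The stalks of $\cH$ have finite-dimensional homology, so cohomology with coefficients in $\cH$ is dual to homology with coefficients in $\cH^\vee$.
The identity is a functional on $H_0(s;\cH^\vee)$.
It vanishes on the kernel of the map to $H_0(\cS;\cH^\vee)$, because each element of that kernel dies in a finite subcomplex.
Hence it extends to a morphism
\[
S:a_0^*\pr^*\cA\to a_\infty^*\pr^*\cA
\]
on all of $\cS$.
This is an equivalence, since it is one at $s$.

By base change, $i^*i_!\pr^*\cA\simeq(a_\infty)_!a_0^*\pr^*\cA$.
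So $S$ is adjoint to a morphism $i^*i_!\pr^*\cA\to\pr^*\cA$.
Its composite with the unit $\pr^*\cA\to i^*i_!\pr^*\cA$ is the restriction of $S$ to the constant spheres, which is an equivalence.
The homology of $\cA$ lies in degrees at most $2n$, so the morphism factors through $i^*\cF$, where
\[
\cF=\tau_{\le2n}\,i_!\pr^*\cA.
\]
This local system has homology in degrees $0,\dots,2n$, and $\pr^*\cA$ is a summand of $i^*\cF$.
Apply Proposition~\ref{prop:criterion}.
\end{proof}

\section{Monodromy invariance}\label{sec:monodromy}

Fix a smooth triangulation of $B$.
Say that two locally Hamiltonian fibrations $(P_0,\Omega_0)$ and $(P_1,\Omega_1)$ \define{agree over the $k$-skeleton} if they are isomorphic over an open neighbourhood $\cN$ of it, by an isomorphism which is symplectic on the fibres and identifies $[\Omega_0]$ with $[\Omega_1]$.

\begin{lemma}\label{lem:skeleton}
Fibrations with conjugate monodromy agree over the 1-skeleton.
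\end{lemma}

\begin{proof}
Identify the fibres over a vertex so that the monodromies are equal.
Extend the identification over a maximal tree by parallel transport.
Along each remaining edge, the two parallel transports differ by a Hamiltonian diffeomorphism.
A Hamiltonian isotopy to this diffeomorphism extends the identification across the edge.
Over the edge, the two forms then differ by $d(H_t\,dt)$, where we may take $H_t$ to vanish near the endpoints.
So the classes agree over the 1-skeleton.
By homotopy invariance, the same holds over a regular neighbourhood.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:two}]
Let $k=1$ for the first theorem and $k=2$ for the second.
In both cases, the fibrations agree over the $k$-skeleton.
Identify them over $\cN$, and write $\Omega_1-\Omega_0=d\theta$ there.
Consider the open subset
\[
X=\big(B\times(0,1)\big)\cup\big(\cN\times(0,3)\big)\cup\big(B\times(2,3)\big)
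\]
of $B\times\R$.
Glue $P_0$, over the first two pieces, to $P_1$, over the third.
Call the result $P$.
Choose a function $\beta$ on $\R$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.
On the three pieces, use the closed forms $\Omega_0$, $\Omega_0+d(\beta\theta)$ and $\Omega_1$.
They agree on the overlaps, and $d\theta$ vanishes on the fibres, so $P\to X$ is locally Hamiltonian.

Let $g_0,g_1:B\to X$ be the inclusions at the levels $\frac12$ and $\frac52$, so that $g_j^*P=P_j$.
They are homotopic over the $k$-skeleton.
The space $X_{\le k}$ has no homotopy groups above degree $k$, so the induced homotopy extends to a homotopy $c\circ g_0\simeq c\circ g_1$ over all of $B$.

By Theorem~\ref{thm:descent}, there are morphisms $\cA(P)\to c^*\cG\to\cA(P)$ whose composite is the identity.
They give a morphism
\[
\cA(P_0)\to g_0^*c^*\cG\simeq g_1^*c^*\cG\to\cA(P_1).
\]
At a vertex of $B$, the middle equivalence is parallel transport along a path in $X$.
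By naturality, the composite at that vertex is parallel transport in $\cA(P)$ along the same path.
Hence the morphism is an equivalence.
Dualising gives \eqref{eq:main}, and the remaining statements follow by taking hypercohomology.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degeneration}]
Call a complex \define{split} if it is the sum of its shifted cohomology sheaves.
Split complexes are preserved by taking summands and by pushing forward along finite coverings.
By transfer, we may therefore assume that the image $\Pi$ of $\mu$ is free.
Lift $\Pi$ to $\Symp(M)$, and let $p_1:P_1\to B$ be the associated flat bundle.
It is locally Hamiltonian with monodromy $\mu$, and it is pulled back from the graph $B\Pi$.
Every bounded local system on a graph is split, since the obstructions lie in $\Ext$-groups of degree at least two.
So $Rp_{1*}\Q$ is split, and Theorem~\ref{thm:main} completes the proof.
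\end{proof}

\section{Torus bundles}\label{sec:examples}

\subsection{Realising a complex}

Set $\pi=\pi_1(B)$, and let $\cE$ be as in Theorem~\ref{thm:realisation}, with differential $d$.
Choose an even integer $r\ge l$, and let $e_1,\dots,e_r$ be the standard basis of $\Z^r$.
Define a $\pi$-lattice with endomorphisms $x_1,\dots,x_r$ by
\[
W=\bigoplus_jE^j\otimes\textstyle\bigwedge^j\Z^r,\qquad x_s(v\otimes\alpha)=dv\otimes(e_s\wedge\alpha).
\]
We have $x_sx_t=0$, since $d^2=0$.
So the automorphisms $1+x_s$ define an action of $\Z^r$ on $W$ which commutes with $\pi$.

The lattice $V=W\oplus W^\vee$ has a canonical symplectic form, and $\pi\times\Z^r$ acts symplectically on the torus $\mathbb{T}=(V\otimes\R)/V$.
Set
\[
M=(\R^r\times\mathbb{T})/\Z^r,\qquad P=\widetilde B\times_\pi M,
\]
where $\widetilde B$ is the universal cover.
With the product symplectic form, $M$ is a closed aspherical symplectic manifold.
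The group $\pi$ acts on it symplectically through $\mathbb{T}$, so the flat bundle $p:P\to B$ is locally Hamiltonian.

\begin{proposition}\label{prop:summand}
The complex $\cE\otimes\Q[-1]$ is a direct summand of $Rp_*\Q$.
\end{proposition}

\begin{proof}
Factor $p$ through the torus bundle $p':P\to B\times T^r$.
Fibrewise multiplication by $2$ acts on $R^qp'_*\Q$ by $2^q$.
These eigenvalues are distinct, so $Rp'_*\Q$ is split; this is Lieberman's trick.
The local system $R^1p'_*\Q=V^\vee\otimes\Q$ has $W\otimes\Q$ as a summand.
Pushing forward along $T^r$, we see that $Rp_*\Q$ contains, as a summand shifted by one, the Koszul complex of $\pi$-modules
\[
\Big(W\otimes\textstyle\bigwedge^*(\xi_1,\dots,\xi_r)\otimes\Q,\quad\partial=\sum_sx_s\otimes(\xi_s\wedge\,\cdot\,)\Big).
\]

Let $GL_r(\Q)$ act on the $e_s$ in the standard way, and dually on the $\xi_s$.
This action is completely reducible, and it commutes with $\partial$ and with $\pi$.
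The invariants are therefore a direct summand.
They are
\[
\bigoplus_jE^j\otimes\Q\,\kappa_j,\qquad\kappa_j=\sum_{|I|=j}e_I\otimes\xi_I.
\]
Since $\partial(v\otimes\kappa_j)=(j+1)\,dv\otimes\kappa_{j+1}$, this complex is isomorphic to $\cE\otimes\Q$.
\end{proof}

\subsection{Nonzero differentials}

\begin{example}\label{eg:torus}
Let $B=T^k$ with $k\ge2$.
For $1\le s\le k$, let $0\to\Z\to U_s\to\Z\to0$ be the extension of $\Z^k$-modules given by the $s$-th generator of $H^1(T^k;\Z)$.
Splice these extensions to form a complex
\[
\cE=(U_1\to U_2\to\dots\to U_k).
\]
Its cohomology is the trivial module $\Z$ in degrees $0$ and $k-1$, and vanishes otherwise.
The class of this $k$-fold extension is the product of the $k$ generators, which spans $H^k(T^k;\Q)$.
Hence $d_k\ne0$ in the hypercohomology spectral sequence of $\cE\otimes\Q$.
By Proposition~\ref{prop:summand}, a shift of this spectral sequence is a summand of the Leray spectral sequence of $P$.
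\end{example}

Proposition~\ref{prop:summand} and Example~\ref{eg:torus} prove Theorem~\ref{thm:realisation}.
For even $k$, the total space in the example is a closed symplectic manifold fibred by symplectic submanifolds.

\appendix
\section{Topological proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:goodwillie}]
By duality, it suffices to show that the cap product with $\uu^b$ is zero as a map
\[
H_{3b}^{S^1}(\cL Y,y;\Q)\to H_b^{S^1}(\cL Y,y;\Q).
\]
Up to homotopy, $Y$ is a filtered union of finite simply connected complexes, and these homology groups commute with the union.
So we may assume that $Y$ is finite, and prove the cohomological statement with $W=\Q$.

Let $(\bigwedge V,d)$ be the minimal Sullivan model of $Y$.
By \cite{VB85}, the cohomology of $(\cL Y)_{hS^1}$ is computed, as a $\Q[\uu]$-algebra, by
\[
\textstyle\mathcal{R}=\Q[\uu]\otimes\bigwedge(V\oplus\overline V),\qquad Dv=dv+\uu\,\overline v,\qquad D\overline v=-s(dv).
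\]
Here $\overline v$ has degree $|v|-1\ge1$, and $s$ is the derivation with $sv=\overline v$ and $s\overline v=0$.

After inverting $\uu$, the elements $v$ and $Dv$, for $v$ in a basis of $V$, are free generators.
Hence the subalgebra $\mathcal{R}'$ generated by $\uu$, $V$ and $DV$ is $\Q[\uu]\otimes\bigwedge(V\oplus DV)$, and its cohomology is $\Q[\uu]$.
Note that $\uu\,\overline v=Dv-dv$ lies in $\mathcal{R}'$.

Let $x\in\mathcal{R}$ be a cocycle of degree $b$.
Each monomial of $x$ has at most $b$ factors from $\overline V$, so $\uu^bx\in\mathcal{R}'$.
Thus $\uu^b[x]$ lies in $\Q[\uu]$.
If $[x]$ restricts to zero at $y$, it follows that $\uu^b[x]=0$.
The relative cohomology is exactly the kernel of this restriction, since the restriction is split surjective.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:closing}]
The first step is a version of Tischler's embedding theorem \cite{Tis77}.
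Replace $W$ by a compact codimension-zero submanifold whose interior contains the closure of $W'$.
Taming is an open condition, so after perturbing and scaling we may assume that the symplectic form $\omega_W$ is integral.

Let $N_0$ be the product of a large complex Grassmannian and a large projective space, with an integral K\"ahler form.
Let $\tau$ be the tautological bundle of the Grassmannian.
Choose $j_0:W\to N_0$ with $j_0^*\tau\cong TW$ and $j_0^*[\omega_{N_0}]=[\omega_W]$.
The first condition fixes the map to the Grassmannian, and the second is then arranged using the projective space.
Write
\[
\omega_W-j_0^*\omega_{N_0}=\sum_{s=1}^mdf_s\wedge dg_s.
\]
By adding terms with $g_s=0$, we may assume that $(f_s)$ is an embedding.
Then $(j_0,f,g)$ embeds $W$ symplectically in the product of $N_0$ with a ball in $\R^{2m}$.
This ball embeds in a rescaled $\C\PP^m$.
We have therefore embedded $W$ symplectically in the closed manifold $N_1=N_0\times\C\PP^m$.

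Choose a complex vector bundle $F$ on $N_1$ such that $F\oplus TN_1$ is the sum of $\tau$ and a trivial bundle.
Let $\widehat W=\PP(F\oplus\C)$.
Give it the sum of a large multiple of $\omega_{N_1}$ and a coupling form, with moment map normalised to vanish at the point $\PP(\C)$ of the fibre.
This form is symplectic \cite[Chapter~6]{MS17}.
It restricts to a multiple of $\omega_{N_1}$ on the section $\PP(\C)=N_1$, whose normal bundle is $F$.

The normal bundle $\nu$ of $W$ in $\widehat W$ satisfies $TW\oplus\nu\cong TW\oplus\C^{l}$ for some $l$, so it is stably trivial.
After adding a trivial summand to $F$, it is trivial.
A symplectic trivialisation of $\nu$ gives a tubular neighbourhood of the interior of $W$, in which the symplectic form is a product along the zero section.
This form tames the product almost complex structure near the closure of $W'\times D$, if the ball $D$ is small.
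The space of tame complex structures on a symplectic vector space is contractible, so the structure extends from there to $\widehat W$.
\end{proof}

\end{document}
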